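\documentclass[11pt,reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{corollary}[proposition]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[proposition]{Definition}
\newtheorem*{openquestion}{Question}
\theoremstyle{remark}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}

\newcommand{\D}{\mathbb D}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\id}{\operatorname{id}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\normT}[1]{\lVert #1\rVert_{\T}}

\title[Smooth non-rigid pseudo-rotations]
{Non-rigid disk pseudo-rotations in $C^\infty$}
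\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We construct $C^\infty$ area-preserving irrational pseudo-rotations of the
closed disk whose iterates stay a definite distance from the identity.
The rotation number can be any irrational with $\log q_{n+1}=O(q_n^\kappa)$
for some $\kappa<1$, and the threshold $1$ is optimal. This answers
Bramham's rigidity question in the negative. Every Diophantine number is
allowed, so Herman's question on the linearization of smooth Diophantine
pseudo-rotations also has a negative answer. In the Diophantine case the
examples can be taken arbitrarily $C^{1,\beta}$-close to the rotation, for
any $\beta<1$. For suitable Liouville rotation numbers, the derivatives of
the iterates grow at a stretched exponential rate along a subsequence.
\end{abstract}

\maketitle

\section{Introduction}

Let $\D$ be the closed unit disk with its standard area, and let
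$\mathcal R_\alpha(z)=e^{2\pi i\alpha}z$. An irrational pseudo-rotation has
the same periodic points as $\mathcal R_\alpha$, and one may ask whether its
iterates, like those of $\mathcal R_\alpha$, must accumulate uniformly at
the identity. This property is called $C^0$-rigidity. It was proved by
Bramham for smooth maps with sufficiently Liouvillean rotation number
\cite{Bramham}, by Avila--Fayad--Le Calvez--Xu--Zhang for $C^2$ maps with
non-Brjuno rotation number \cite{AFLXZ}, and by Wang--Yu for $C^{1,\beta}$
maps in the same arithmetic range \cite{WY}. The general problem is
\cite[Question~2]{Bramham}:
\begin{center}
\emph{Must a smooth irrational pseudo-rotation be $C^0$-rigid?}
\end{center}
It is posed for each class $C^k$ in \cite[Question~3]{AFLXZ} and
\cite[Question~13]{FK}. For Diophantine rotation numbers it is a weak form
of Herman's problem, which asks whether such a map is smoothly conjugate to
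the rotation; see \cite{Herman} and \cite[Question~6]{FK}.

The known counterexamples lie below $C^2$. Liu--Wang--Yu \cite{LWY} found
$C^1$ examples for every Brjuno rotation number, and $C^{1,\beta}$ examples,
$0<\beta<1$, under a weighted Brjuno condition which forces
$q_{n+1}=o(q_n^{1/\beta})$. Wang--Yu \cite{WY} extended the $C^1$ examples
to all $\alpha$ with $\log q_{n+1}=o(q_n)$, and recorded the cases $k\ge2$
as open. In both papers non-rigidity comes from a Denjoy diffeomorphism of
a smooth invariant circle. Denjoy's theorem excludes this mechanism in
class $C^2$.

Theorem~\ref{thm:main} gives counterexamples of class $C^\infty$. It
therefore settles the rigidity question for all $k\le\infty$, together with
the smooth case of Herman's problem. We do not treat the real-analytic case.

\subsection{Definitions and conventions}

Put $\T=\R/\Z$, and let $\normT{x}$ be the distance from $x$ to $\Z$.
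Smooth means $C^\infty$, and products of maps are compositions. We write
$Q(a)=[-a,a]^2$. The $C^{1,\beta}$ norm of a map is its $C^1$ norm plus the
$\beta$-H\"older seminorm of its derivative.

\begin{definition}
An \emph{irrational pseudo-rotation} is a homeomorphism $F$ of $\D$ which
preserves area and orientation, fixes $0$, and has no other periodic point.
Its rotation number $\rot(F)$ is that of $F|_{\partial\D}$. It is
\emph{$C^0$-rigid} if $F^{m_j}\to\id$ uniformly for some $m_j\to\infty$.
\end{definition}

\begin{definition}
Let $\alpha$ be irrational, with convergents $p_n/q_n$. We call the $q_n$
the \emph{denominators} of $\alpha$, and set
\[
 \kappa(\alpha):=\limsup_{n\to\infty}\frac{\log\log q_{n+1}}{\log q_n}
 \in[0,\infty].
\]
\end{definition}

\subsection{Main results}

\begin{theorem}\label{thm:main}
Let $\alpha$ be irrational with $\kappa(\alpha)<1$. There is a $C^\infty$
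diffeomorphism $F$ of $\D$ which is an irrational pseudo-rotation with
$\rot(F)=\alpha$ and satisfies
\[
 \inf_{m\ge1}\|F^m-\id\|_{C^0(\D)}>0 .
\]
In particular, $F$ is not $C^0$-rigid. Moreover:
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item $F=\mathcal R_\alpha$ near $0$ and near $\partial\D$, and $F$ is a
$C^\infty$ limit of conjugates of $\mathcal R_\alpha$ by smooth
area-preserving diffeomorphisms;
\item there is an invariant continuum $\Lambda$ of zero area such that
$F|_{\D\setminus\Lambda}$ is smoothly conjugate to the restriction of
$\mathcal R_\alpha$ to the complement of one invariant circle.
\end{enumerate}
\end{theorem}

\begin{remark}\label{rem:range}
Every Diophantine number has $\kappa(\alpha)=0$. This includes all the
weighted Brjuno classes of \cite{LWY}. Many Liouville numbers are covered
as well. If $\kappa(\alpha)>1$, then $\limsup q_n^{-1}\log q_{n+1}=\infty$,
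and every Lipschitz pseudo-rotation with rotation number $\alpha$ is
$C^0$-rigid \cite[Theorem~2]{AFLXZ}. Thus the critical value of
$\kappa(\alpha)$ is $1$ in every regularity class from Lipschitz to
$C^\infty$.
\end{remark}

Since rigidity is invariant under topological conjugacy, we obtain negative
answers to the smooth case of \cite[Question~6]{FK} and to
\cite[Question~7]{FK}.

\begin{corollary}\label{cor:herman}
For every Diophantine $\alpha$ there is a smooth irrational pseudo-rotation
with rotation number $\alpha$ which is not topologically conjugate to
$\mathcal R_\alpha$. The smooth area-preserving conjugacy class of
$\mathcal R_\alpha$ is not closed in the $C^\infty$ topology.
\end{corollary}

By Herman's last geometric theorem, a smooth Diophantine pseudo-rotation
that is close enough to $\mathcal R_\alpha$ in a sufficiently high $C^s$
norm is conjugate to it \cite{FKHerman}. Closeness in $C^{1,\beta}$ does
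not suffice. The next statement strengthens \cite[Theorem~2(ii)]{LWY},
where the maps themselves are only $C^{1,\beta}$.

\begin{theorem}\label{thm:local}
Let $0<\beta<1$ and suppose that $(1+\beta)(1+\kappa(\alpha))<2$. For every
$\varepsilon>0$, the smooth map in Theorem~\ref{thm:main} can be chosen
with
\[
 \|F-\mathcal R_\alpha\|_{C^{1,\beta}(\D)}<\varepsilon .
\]
\end{theorem}

\subsection{Derivative growth and an open problem}

The following corollary answers both parts of \cite[Question~4]{AFLXZ} and
\cite[Question~15]{FK} in the negative, in their original smooth form.
Superpolynomial growth was known in class $C^1$ \cite{LWY}.

\begin{corollary}\label{cor:growth}
For every $0<\theta<1$ there is a smooth irrational pseudo-rotation $F$
with Liouville rotation number which is not $C^0$-rigid and satisfies
$\|DF^m\|_{C^0(\D)}\ge\exp(m^\theta)$ for infinitely many $m$.
\end{corollary}

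Our construction does not reach the Brjuno numbers with
$\kappa(\alpha)=1$, for which \cite{LWY} provides $C^1$ examples. They are
now the only rotation numbers left in the smooth rigidity problem.

\begin{openquestion}
Which Brjuno numbers with $\kappa(\alpha)=1$ are rotation numbers of smooth
pseudo-rotations that are not $C^0$-rigid?
\end{openquestion}

\subsection{Construction and proof strategy}

We work on an annulus with its rotation $R$, and obtain $F$ as the limit of
$F_n=G_nRG_n^{-1}$, where $G_{n+1}=G_nM_n$. The map $M_n$ is supported in a
rotation tower of about $T_n$ squares of side $1/(2T_n)$. From one level to
the next it changes by at most one factor, called a letter. To make
$F_{n+1}-F_n$ small, each letter has to be close to the identity
\emph{after conjugation by $G_n$}. The letter itself need not be.

We exploit this at a scale $\delta_n$ that is smaller than every power of
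$1/T_n$. A translation by $\delta_nT_n^2$ or less, cut off at scale
$1/T_n$, is very small in every $C^k$ norm. Suppose that on many levels of
the tower the previous map $M_{n-1}$ acts, up to an affine map, as a shear
$X$ with detail at scale $\delta_n$. On such a level we may use the letter
$X^{-1}pX$, where $p$ is a cut-off translation, at the cost of $p$ alone.
Commutators of $X$ with translations then extract any piece of the profile
of $X$. In this way stage $n$ can perform long compositions of prescribed
shears at scale $\delta_n$.

The main point is that stage $n$ can in turn produce the shears needed by
stage $n+1$. Section~\ref{sec:shears} provides compositions of logarithmic
length which compress a shear, and which make one shear act on many squares
at once. Section~\ref{sec:towers} locates these squares along the rotation
orbit. Section~\ref{sec:profiles} constructs profiles each of which contains
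a flattened copy of the next. The maps $M_n$ are defined in
Section~\ref{sec:hamiltonian} and estimated in Section~\ref{sec:estimates}.
On level $0$, the map $M_n$ stretches scale $\delta_{n+1}$ to scale
$\delta_n$, and this gives non-rigidity in Section~\ref{sec:convergence}.
The hypothesis on $\alpha$ is used only in Section~\ref{sec:schedules}.

Several ingredients have precedents. Successive conjugation is due to
Anosov--Katok \cite{AK}. We take from \cite{LWY} the use of nested squeezes
that vary along towers of the fixed rotation. In \cite{WY} the perturbation
sites are chosen in view of the earlier stages, so as to have disjoint
supports. Realizing a composition by small perturbations along a long orbit
is the theme of \cite{BGH}, and steering a sensitive system by tiny controls
goes back to \cite{OGY}. Storing a sequence of maps in one smooth generator
and retrieving them by commutators is a device from the study of distortion
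elements \cite{CF,Avila}. The way each stage reproduces the next is
analogous to self-simulation in tilings \cite{DRS}. The proofs of
Theorems~\ref{thm:main} and~\ref{thm:local} use no result from these papers.

Throughout Sections~\ref{sec:shears}--\ref{sec:convergence} we fix
$0<\kappa<\gamma<1$ and an integer $d\ge2$ such that
\begin{equation}\label{eq:d}
 \frac{\log d}{\log N}>\gamma,\qquad\text{where }N:=10d .
\end{equation}
We also fix a smooth $\chi:\R\to[0,1]$, equal to one on $[-1,1]$ and
supported in $(-2,2)$. Constants $C$ depend only on the fixed choices, and
constants $C_k$ may also depend on an order of differentiation $k$. They
may change from line to line. They never depend on the stage $n$ or on the
tower heights.

\section{Shear models in the plane}\label{sec:shears}

For a smooth $\sigma:\R\to\R$, the \emph{shears with profile $\sigma$} are
\[
 V_\sigma(u,v)=(u,v+\sigma(u)),\qquad H_\sigma(u,v)=(u+\sigma(v),v).
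\]
For $\lambda>0$ put $L_\lambda(u,v)=(\lambda u,v/\lambda)$ and
$\sigma^{[\lambda]}(t)=\lambda\sigma(\lambda t)$. Then
\begin{equation}\label{eq:scaling}
 V_\sigma L_\lambda=L_\lambda V_{\sigma^{[\lambda]}},\qquad
 (\sigma^{[\lambda]})^{[\mu]}=\sigma^{[\lambda\mu]} .
\end{equation}

We fix two smooth functions $s$ and $\zeta$. The function $s$ is odd,
compactly supported, nonnegative on $[0,\infty)$, and equal to $3t/2$ for
$|t|\le20$. The staircase $\zeta$ vanishes on $[-\frac13,\frac13]$ and
satisfies $\zeta(t+1)=\zeta(t)+1$.

\begin{definition}
The \emph{standard profiles} are $\pm s$, $\pm\zeta$, and the linear
functions $ct$ with $|c|\le4N^2$. A \emph{word} is a finite sequence of
shears. We write it as a product, applied from right to left, and use the
same symbol for the resulting map. A word is \emph{standard} if all its
profiles are standard. It has \emph{size at most $a$ on a set $U$} if it
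has at most $a$ factors, and $U$ and all its successive images lie in
$Q(a)$.
\end{definition}

Every standard profile satisfies
\begin{equation}\label{eq:standard}
 |\sigma(t)|\le C|t|,\qquad \|\sigma^{(k)}\|_\infty\le C_k\quad(k\ge1).
\end{equation}
For $1\le\lambda\le2N$ the map $L_\lambda$ is a standard word, because
\[
 L_\lambda=H_{(\lambda-\lambda^2)t}\,V_{-t/\lambda}\,
 H_{(\lambda-1)t}\,V_t .
\]
So is the rotation by an angle $|\vartheta|\le\pi/2$, which equals
$H_{-ct}V_{t\sin\vartheta}H_{-ct}$ with $c=\tan(\vartheta/2)$.

The first model is a saddle from which escaping points leave slowly and
never return.

\begin{lemma}\label{lem:saddle}
For every $\lambda\ge1$ there is a standard word $E_\lambda$ with the
following properties.
\begin{enumerate}[label=\textnormal{(E\arabic*)}]
\item If $|v|\le2$ and $\lambda|u|\le1$, then
$E_\lambda(u,v)=L_\lambda(u,v)$.
\item If $|v|\le2$ and $\pm\lambda u\ge1$, then the first coordinate $u'$
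of $E_\lambda(u,v)$ satisfies $\pm u'\ge1$.
\item For $a\ge1$, the word $E_\lambda$ and its inverse word have size at
most $C(a+\log\lambda)$ on $Q(a)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $O$ be the rotation $O(u,v)=(2u-v,u+2v)/\sqrt5$, and put
$g=O^{-1}H_sV_sO$. On $Q(5)$ the map $H_sV_s$ is linear, with matrix
$\left(\begin{smallmatrix}13/4&3/2\\3/2&1\end{smallmatrix}\right)$. Its
eigenvectors $(2,1)$ and $(-1,2)$ have eigenvalues $4$ and $1/4$. Hence
\begin{equation}\label{eq:g-linear}
 g=L_4\quad\text{on }[-4,4]\times[-2,2].
\end{equation}
On the quadrant $[0,\infty)^2$, neither $V_s$ nor $H_s$ decreases a
coordinate. The first coordinate of $O^{-1}(u,v)$ is $(2u+v)/\sqrt5$. It
follows that $g$ maps the cone $\mathcal C=O^{-1}([0,\infty)^2)$ into
itself and does not decrease the first coordinate there. This cone contains
$[4,\infty)\times[-2,2]$.

Write $\lambda=4^m\lambda'$ with $1\le\lambda'<4$, and set
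$E_\lambda=g^mL_{\lambda'}$. Then (E1) follows from \eqref{eq:g-linear}.
Suppose that $|v|\le2$ and $\lambda u\ge1$. If all $m$ applications of $g$
take place in the rectangle of \eqref{eq:g-linear}, then $u'=\lambda u$.
Otherwise the orbit enters $[4,\infty)\times[-2,2]$, and then $u'\ge4$.
Since $g$ is odd, this proves (E2). Finally, $O$ is an isometry and $s$ is
bounded, so $|g^{\pm i}(z)|\le|z|+Ci$. The boundedly many shears inside one
factor $g^{\pm1}$ or $L_{\lambda'}^{\pm1}$ multiply norms by at most $C$.
This gives (E3).
\end{proof}

For a profile $\phi$, define the word
\[
 S_\lambda(\phi):=E_\lambda^{-1}V_\phi E_\lambda .
\]
Let $\overline S_\lambda(\phi)$ be obtained from it by exchanging $V$ and
$H$ in every factor.

\begin{lemma}\label{lem:thin}
Let $\lambda\ge1$, $\supp\phi\subset[-1,1]$, and
$\lambda\|\phi\|_\infty\le1$. Then
\[
 S_\lambda(\phi)=V_{\phi^{[\lambda]}},\qquad
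 \overline S_\lambda(\phi)=H_{\phi^{[\lambda]}}
 \qquad\text{on all of }Q(1),
\]
and both words have size at most $C(1+\log\lambda)$ on $Q(1)$.
\end{lemma}

\begin{proof}
Let $(u,v)\in Q(1)$. If $\lambda|u|\ge1$, then $V_\phi$ fixes
$E_\lambda(u,v)$ by (E2), so both sides of the first identity fix $(u,v)$.
If $\lambda|u|\le1$, then (E1) applies both to $(u,v)$ and to
$V_{\phi^{[\lambda]}}(u,v)$, since $\|\phi^{[\lambda]}\|_\infty\le1$. By
\eqref{eq:scaling},
\[
 V_\phi E_\lambda(u,v)=L_\lambda V_{\phi^{[\lambda]}}(u,v)
 =E_\lambda V_{\phi^{[\lambda]}}(u,v).
\]
The size bound follows from (E3). Conjugation by $(u,v)\mapsto(v,u)$ gives
the assertions for $\overline S_\lambda(\phi)$.
\end{proof}

The last model is a baker's map. It moves exponentially many small squares
from the horizontal axis to the vertical axis.

\begin{lemma}\label{lem:stack}
Let $b\ge1$, let $\xi_i\in[\frac12N^{-i},N^{-i}]$ for $1\le i\le b$, and
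put $\mu=N/\xi_b$. There is a standard word $B$ with the following
property. If $c=\sum_{i=1}^be_i\xi_i$ with integers $|e_i|\le d$, then
$|c|\le\frac14$, and there is $v_c\in\R$ such that
\[
 B\bigl((c,0)+z\bigr)=(0,v_c)+L_\mu z\in Q(1)
 \qquad\text{for all }z\in Q\bigl(\tfrac1{2\mu}\bigr).
\]
The size of $B$ on $(c,0)+Q(\frac1{2\mu})$ is at most $Cb$. Moreover,
$c\ne0$ unless all $e_i$ vanish.
\end{lemma}

\begin{proof}
Put $\xi_0=1$ and $N_i=\xi_{i-1}/\xi_i\in[N/2,2N]$, and define
\[
 B=L_N\,g_b\cdots g_1,\qquad g_i=H_{-\zeta}V_\zeta L_{N_i}.
\]
Set $u_i=\sum_{l>i}e_l\xi_l/\xi_i$ for $0\le i\le b$. Then $u_0=c$,
$u_b=0$, and
\[
 |u_i|\le\frac{2d}{N-1}\le\frac14,\qquad N_iu_{i-1}=e_i+u_i .
\]
If $e_i$ is the first nonzero digit, then $c=\xi_i(e_i+u_i)\ne0$. Next set
$v_0=0$ and $v_i=e_i+v_{i-1}/N_i$. By induction, $|v_i|\le d+\frac14$ and
$|v_{i-1}/N_i|\le\frac14$.

We claim that $g_i\cdots g_1$ sends $(c,0)+z$ to
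$(u_i,v_i)+L_{1/\xi_i}z$. Assume this for $i-1$. After $L_{N_i}$ the point
is
\[
 (e_i+u_i,\ v_{i-1}/N_i)+L_{1/\xi_i}z,
 \qquad L_{1/\xi_i}z\in Q\bigl(\tfrac1{2N}\bigr)
 \subset Q\bigl(\tfrac1{12}\bigr).
\]
It lies in $(e_i,0)+Q(\frac13)$. Hence $V_\zeta$ adds $e_i$ to the second
coordinate, and then $H_{-\zeta}$ subtracts $e_i$ from the first. This
proves the claim. The last factor $L_N$ gives the stated formula with
$v_c=v_b/N$, and the image lies in $Q(1)$ because $|v_c|\le\frac12$ and
$L_\mu z\in Q(\frac12)$. The word has $6b+4$ factors, and all intermediate
points lie in $Q(C)$.
\end{proof}

\section{Rotation towers and close returns}\label{sec:towers}

Let $\A=\T\times[-1,1]$, with coordinates $(x,y)$, and let
$R(x,y)=(x+\alpha,y)$. We use two elementary facts about a denominator $q$
of $\alpha$. Best approximation gives
\begin{equation}\label{eq:separation}
 \normT{j\alpha}>\frac1{2q}\qquad(0<|j|<q).
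\end{equation}
Also, since $|\alpha-p/q|<q^{-2}$, every closed arc of length at least
$3/q$ contains a point $j\alpha$ with $0\le j<q$.

\begin{definition}
A \emph{schedule} is a sequence $(T_n)_{n\ge0}$ of denominators of $\alpha$
such that
\begin{equation}\label{eq:schedule}
 \log T_n\,\log\log T_n\le\log T_{n+1}\le T_n^\kappa\log T_n .
\end{equation}
\end{definition}

Schedules with arbitrarily large $T_0$ are constructed in
Section~\ref{sec:schedules}. Given one, put
\begin{gather*}
 \delta_0=\tfrac1{20}T_0^{-1-\gamma},\qquad
 \delta_n=T_n^{-\sqrt{\log\log T_n}}\quad(n\ge1),\\
 r_n=\frac{\delta_{n+1}}{\delta_n},\qquad K_n=T_n^\gamma,\qquad
 \rho_n=\frac1{4T_n\delta_n}.
\end{gather*}
In particular, $\rho_0=5K_0$. For every fixed $A>0$,
\begin{equation}\label{eq:scales}
 \delta_n^{-A}=o(T_{n+1}),\qquad r_nT_{n+1}^A\to0,\qquad
 \log(1/\delta_{n+1})=o(K_n).
\end{equation}
Indeed, the first relation follows from the lower bound in
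\eqref{eq:schedule}. The second follows from the first and the definition
of $\delta_{n+1}$. The third follows from the upper bound in
\eqref{eq:schedule} and $\kappa<\gamma$.

Here and below, limits are taken as $T_n\to\infty$, and they are uniform in
$n$ and in the schedule. We assume $T_0$ so large that the finitely many
inequalities which we deduce from such limits, and which do not involve an
arbitrary order $k$, hold for every $n$.

The \emph{levels} of the tower at stage $n$ are the images of the maps
\[
 \iota_{n,j}:Q(\rho_n)\to\A,\qquad
 \iota_{n,j}(z)=(j\alpha,0)+\delta_nz,\qquad |j|<T_n/2 .
\]
They are squares of side $1/(2T_n)$, pairwise disjoint by
\eqref{eq:separation}, and $R\,\iota_{n,j}=\iota_{n,j+1}$. The next lemma
finds many levels of stage $n+1$ that lie in level $0$ of stage $n$ and can
be stacked by a single short word.

\begin{lemma}\label{lem:returns}
For every $n\ge0$ there are a set
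$\mathcal J_{n+1}\subset\Z\cap[-T_{n+1}/4,T_{n+1}/4]$, a number
$1\le\mu_n\le T_{n+1}$, and a standard word $B_n$ with the following
properties.
\begin{enumerate}[label=\textnormal{(\roman*)}]
\item The set $\mathcal J_{n+1}$ contains $0$ and at least $K_{n+1}$
integers of each sign. Distinct elements differ by at least $T_n$.
\item For $j\in\mathcal J_{n+1}$ there is $c_j\in\R$ such that
$j\alpha\equiv\delta_nc_j\pmod1$ and
$U_j:=(c_j,0)+Q(r_n\rho_{n+1})\subset Q(1)$.
\item For $j\in\mathcal J_{n+1}$, the word $B_n$ has size at most
$C\log T_{n+1}$ on $U_j$, and there is $v_j\in\R$ such that
\[
 B_n\bigl((c_j,0)+z\bigr)=(0,v_j)+L_{\mu_n}z\in Q(1)
 \qquad\bigl(z\in Q(r_n\rho_{n+1})\bigr).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
Write $T=T_{n+1}$, and let $b$ be the largest integer with
$N^b\le\delta_nT/(10N)$. By \eqref{eq:scales}, $N^b=T^{1-o(1)}$. For
$1\le i\le b$ the arc $\delta_n[\frac12N^{-i},N^{-i}]$ is longer than
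$3/T$. Choose an integer $0\le t_i<T$ with
\[
 t_i\alpha\equiv\delta_n\xi_i\pmod1,\qquad
 \xi_i\in[\tfrac12N^{-i},N^{-i}].
\]
Let $B_n$ and $\mu_n$ be given by Lemma~\ref{lem:stack}. Then
$\mu_n\le2N^{b+1}\le\delta_nT/5$, so
\[
 r_n\rho_{n+1}=\frac1{4T\delta_n}\le\frac1{2\mu_n}.
\]

Consider the integers $\sum_ie_it_i$ with digits $0\le e_i<d$. If $j$ is
the difference of two such sums with different digits, then
$j\alpha\equiv\delta_nc_j$, where $c_j$ has the form in
Lemma~\ref{lem:stack} and $0<|c_j|\le\frac14$. In particular $j\ne0$, and
\eqref{eq:separation} with $q=T_n$ gives $|j|\ge T_n$. Properties (ii) and
(iii) hold for every such $j$, and also for $j=0$ with $c_0=0$.

We thus have $d^b$ distinct integers in $[0,bdT)$. Some interval of length
$T/4$ contains at least $d^b/(4bd)$ of them. Subtract a median element from
those in this interval, and call the resulting set $\mathcal J_{n+1}$. It
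has at least
\[
 \frac{d^b}{8bd}-1=T^{\log d/\log N-o(1)}
\]
elements of each sign. By \eqref{eq:d}, this exceeds $T^\gamma=K_{n+1}$.
\end{proof}

\section{Self-reproducing profiles}\label{sec:profiles}

Set $\lambda_n=1/(r_nT_{n+1}^2)$. By \eqref{eq:scales},
$\mu_n\le\lambda_n\le1/\delta_{n+1}$. Let
$\sigma_{n,1},\dots,\sigma_{n,I_n}$ be the profiles occurring in the
standard words
\[
 E_{1/r_n},\qquad E_{\lambda_n}^{\pm1},\qquad
 E_{\lambda_n/\mu_n}^{\pm1},\qquad B_n .
\]
Then $I_n\le C\log(1/\delta_{n+1})\le K_n$. These lists are now fixed for
all $n$. We store the $n$-th list in a single function $\psi_n$, together
with a flattened copy $\phi_n$ of $\psi_{n+1}$.

\begin{proposition}\label{prop:profiles}
There are smooth functions $\psi_n,\phi_n:\R\to\R$, $n\ge0$, such that:
\begin{enumerate}[label=\textnormal{(P\arabic*)}]
\item $\supp\phi_n\subset[-1,1]$, $\|\psi_n\|_\infty\le CT_n^2$, and
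$\|\psi_n^{(k)}\|_\infty+\|\phi_n^{(k)}\|_\infty\le C_k$ for $k\ge1$;
\item for $|t|\le K_n$ and $1\le i\le I_n$,
\[
 \psi_n(t-4K_n)=0,\qquad \psi_n(t)=\phi_n(t),\qquad
 \psi_n(t+4iK_n)=\sigma_{n,i}(t);
\]
\item $\phi_n^{[\lambda_n]}(t)=r_n\psi_{n+1}(t/r_n)$ and
$\lambda_n\|\phi_n\|_\infty\le1$.
\end{enumerate}
\end{proposition}

\begin{proof}
Put
\[
 \tau_n(t)=\sum_{i=1}^{I_n}
 \chi\Bigl(\frac{t-4iK_n}{K_n}\Bigr)\,\sigma_{n,i}(t-4iK_n).
\]
The summands have disjoint supports, contained in
$[2K_n,4K_n^2+2K_n]\subset[2K_n,T_n^2]$. By \eqref{eq:standard} and the
Leibniz rule, $\|\tau_n^{(k)}\|_\infty\le C_k$ for $k\ge1$. Define linear
operators
\[
 (\mathcal L_nf)(t)=r_n^2T_{n+1}^2\,f(T_{n+1}^2t).
\]
If $f$ is supported in $[-T_{n+1}^2,T_{n+1}^2]$, then $\mathcal L_nf$ is
supported in $[-1,1]$. Also,
\[
 \|(\mathcal L_nf)^{(k)}\|_\infty
 =r_n^2T_{n+1}^{2k+2}\,\|f^{(k)}\|_\infty .
\]
For fixed $k$, \eqref{eq:scales} shows that the factor
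$r_n^2T_{n+1}^{2k+2}$ is always at most $C_k$, and that it exceeds $1/2$
for at most $C_k$ values of $n$. Hence the series
\[
 \phi_n:=\sum_{m>n}\mathcal L_n\mathcal L_{n+1}\cdots\mathcal L_{m-1}\tau_m
\]
converges in every $C^k$. Its sum is supported in $[-1,1]$ and satisfies
$\|\phi_n^{(k)}\|_\infty\le C_k$ for $k\ge1$.

Set $\psi_n=\tau_n+\phi_n$. This function is supported in $[-1,T_n^2]$ and
has derivative bounded by $C$, which completes (P1). Property (P2) follows
from the positions of the supports. By construction
$\phi_n=\mathcal L_n\psi_{n+1}$, and this is the identity in (P3). It gives
$\lambda_n\|\phi_n\|_\infty=r_n\|\psi_{n+1}\|_\infty
\le Cr_nT_{n+1}^2\le1$.
\end{proof}

Stage $n$ will carry out the three words
\begin{equation}\label{eq:words}
 \mathsf E_n=E_{1/r_n},\qquad
 \mathsf H_n=\overline S_{\lambda_n}(\phi_n),\qquad
 \mathsf V_n=S_{\lambda_n/\mu_n}(\phi_n)\,B_n .
\end{equation}
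The \emph{working set} of $\mathsf E_n$ and $\mathsf H_n$ is $Q(1)$. That
of $\mathsf V_n$ is the union of the squares $U_j$,
$j\in\mathcal J_{n+1}$. By Lemmas~\ref{lem:saddle}, \ref{lem:thin} and
\ref{lem:returns}, each word has size at most
\begin{equation}\label{eq:size}
 C\log(1/\delta_{n+1})\le K_n/100
\end{equation}
on its working set.

\begin{lemma}\label{lem:reproduce}
For $j\in\mathcal J_{n+1}$ and $z\in Q(\rho_{n+1})$,
\begin{align*}
 \mathsf H_n\bigl((c_j,0)+r_nz\bigr)&=(c_j,0)+r_nH_{\psi_{n+1}}(z),\\
 \mathsf V_n\bigl((c_j,0)+r_nz\bigr)
 &=(0,v_j)+r_nL_{\mu_n}V_{\psi_{n+1}}(z).
\end{align*}
\end{lemma}

\begin{proof}
Let $f=\phi_n^{[\lambda_n]}$. By (P3), $H_f(r_nz)=r_nH_{\psi_{n+1}}(z)$ and
$V_f(r_nz)=r_nV_{\psi_{n+1}}(z)$. Lemma~\ref{lem:thin} gives
$\mathsf H_n=H_f$ on $U_j$, and $H_f$ commutes with horizontal
translations. This proves the first identity.

The word $B_n$ sends $(c_j,0)+r_nz$ to $(0,v_j)+L_{\mu_n}(r_nz)\in Q(1)$.
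There $S_{\lambda_n/\mu_n}(\phi_n)$ acts as the vertical shear with profile
$\phi_n^{[\lambda_n/\mu_n]}$, which commutes with vertical translations. By
\eqref{eq:scaling}, the final image is $(0,v_j)+L_{\mu_n}V_f(r_nz)$.
\end{proof}

\section{Hamiltonian realization along the towers}\label{sec:hamiltonian}

We first express the words \eqref{eq:words} as products of area-preserving
diffeomorphisms supported in the interior of $Q(\rho_n)$. The vector field
of a Hamiltonian $\mathcal H$ is
$(\partial_v\mathcal H,-\partial_u\mathcal H)$.

\subsection{Letters}

Let $n\ge1$, so that $T_n^2=o(\rho_n)$. For $w\in\R^2$ with $|w|\le T_n^2$,
let $p_w$ be the time-one map of
\[
 \chi(4u/\rho_n)\,\chi(4v/\rho_n)\,(w_1v-w_2u).
\]
It is supported in $Q(\rho_n/2)$, it is the translation by $w$ on
$Q(\rho_n/8)$, and $p_w^{-1}=p_{-w}$. In the coordinate $z/\rho_n$ its
vector field has $C^k$ norm at most $C_k|w|/\rho_n$. Hence
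\begin{equation}\label{eq:nudge}
 \|D^k(p_w-\id)\|_\infty\le C_kT_n^2\rho_n^{-k}\qquad(k\ge0).
\end{equation}

\begin{definition}
For $n\ge1$, put $\mathcal X_n=\{\id,H_{\psi_n},V_{\psi_n}\}$. A
\emph{letter of stage $n$ and type $X\in\mathcal X_n$} is a map
$X^{-1}p_wX$ with $|w|\le T_n^2$.
\end{definition}

By (P1), $X$ moves points by at most $CT_n^2$. Thus every letter is
supported in the interior of $Q(\rho_n)$. Its inverse is a letter of the
same type.

Stage $0$ has no earlier stage to draw on, so we cut off its shears
directly. To a shear $V_\sigma$ or $H_\sigma$ occurring in \eqref{eq:words}
for $n=0$ we associate, respectively, the Hamiltonian
\[
 -\chi\Bigl(\frac u{2K_0}\Bigr)\chi\Bigl(\frac v{2K_0}\Bigr)\int_0^u\sigma
 \qquad\text{or}\qquad
 \chi\Bigl(\frac u{2K_0}\Bigr)\chi\Bigl(\frac v{2K_0}\Bigr)\int_0^v\sigma .
\]
It is supported in $Q(4K_0)$, hence in the interior of $Q(\rho_0)$. By
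\eqref{eq:standard} and (P1), its vector field is bounded by $CK_0$, and
its derivatives of order $k\ge1$ are bounded by $C_k$. Put
$\nu=\lfloor T_0^{1-\gamma}\rfloor$. The \emph{letters of stage $0$} are
the time-$(\pm1/\nu)$ maps $\ell$ of these Hamiltonians. They satisfy
\begin{equation}\label{eq:first-letters}
 \|\ell-\id\|_\infty\le CK_0/\nu,\qquad
 \|D^k(\ell-\id)\|_\infty\le C_k/\nu\quad(k\ge1).
\end{equation}

\begin{lemma}\label{lem:realize}
For every $n\ge0$ there are products $\widehat{\mathsf E}_n$,
$\widehat{\mathsf H}_n$, $\widehat{\mathsf V}_n$ of letters of stage $n$
which agree with $\mathsf E_n$, $\mathsf H_n$, $\mathsf V_n$ on the
respective working sets. They use three letters per shear if $n\ge1$, and
$\nu$ equal letters per shear if $n=0$.
\end{lemma}

\begin{proof}
By \eqref{eq:size}, it suffices to reproduce each shear at those points of
$Q(K_n)$ whose image also lies in $Q(K_n)$. For $n=0$, the time-one map of
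the associated Hamiltonian does so.

Let $n\ge1$, $\psi=\psi_n$, $c'=-4K_n$, and $c=4iK_n$ with
$0\le i\le I_n$. Then $|c|$, $|c'|$ and $|c-c'|$ are at most $T_n^2$. For
$(u,v)\in Q(K_n)$,
\[
 p_{(-c',0)}\bigl(V_\psi^{-1}p_{(c'-c,0)}V_\psi\bigr)p_{(c,0)}(u,v)
 =\bigl(u,\ v+\psi(u+c)-\psi(u+c')\bigr).
\]
Indeed, all intermediate points lie in $Q(CT_n^2)\subset Q(\rho_n/8)$,
where the maps $p_w$ are translations. By (P2), the right-hand side is
$V_{\phi_n}(u,v)$ if $i=0$, and $V_{\sigma_{n,i}}(u,v)$ otherwise.
Horizontal shears are obtained in the same way from $H_\psi$ and vertical
translations. This covers every shear in \eqref{eq:words}.
\end{proof}

\subsection{Placement of the letters}

List the letters of
\begin{equation}\label{eq:list}
 \widehat{\mathsf E}_n,\quad \widehat{\mathsf E}_n^{-1},\quad
 \widehat{\mathsf H}_n,\quad \widehat{\mathsf H}_n^{-1},\quad
 \widehat{\mathsf V}_n,\quad \widehat{\mathsf V}_n^{-1}
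\end{equation}
block by block, each block in its order of application. An inverse block
consists of the inverse letters in reverse order. By \eqref{eq:size}, the
list has at most $K_n$ entries if $n\ge1$, and at most $T_0/10$ if $n=0$.

A \emph{placement} assigns to these entries strictly increasing integers
$j$ with $|j|<T_n/3$, negative for the first block and positive for the
other five. Let $\ell_{n,j}$ be the letter placed at $j$, or the identity
if there is none. Define
\[
 W_{n,j}=\id\quad(j\le-T_n/3),\qquad W_{n,j+1}=\ell_{n,j}W_{n,j}.
\]
The blocks cancel in pairs, so $W_{n,j}=\id$ also for $j\ge T_n/3+1$. Set
\begin{equation}\label{eq:M}
 M_n=\iota_{n,j}W_{n,j}\iota_{n,j}^{-1}\ \text{ on level }j,
 \qquad M_n=\id\ \text{ off the tower}.
\end{equation}
This is a smooth area-preserving diffeomorphism of $\A$. Since
$R\,\iota_{n,j}=\iota_{n,j+1}$, its \emph{defect}
$\Delta_n:=R^{-1}M_nRM_n^{-1}$ satisfies
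\begin{equation}\label{eq:defect}
 \Delta_n=\iota_{n,j}\ell_{n,j}\iota_{n,j}^{-1}\ \text{ on level }j,
 \qquad \Delta_n=\id\ \text{ off the tower}.
\end{equation}
For every placement, $W_{n,0}=\widehat{\mathsf E}_n$. Moreover, each of
$\id$, $\widehat{\mathsf H}_n$, $\widehat{\mathsf V}_n$ equals $W_{n,i}$
for some $|i|<T_n/2$.

\begin{proposition}\label{prop:placement}
The placements can be chosen so that the following holds for every
$n\ge1$. If a letter of type $X$ is placed at $j$, then
\begin{equation}\label{eq:matched}
 M_{n-1}\,\iota_{n,j}=A_{n,j}X\qquad\text{on }Q(\rho_n),
\end{equation}
where $A_{n,j}$ is affine with linear part $\delta_nL_\mu$ for some
$1\le\mu\le T_n$.
\end{proposition}

\begin{proof}
Take any placement at stage $0$. Suppose that $M_n$ has been defined. For
$X=\id$, $H_{\psi_{n+1}}$, $V_{\psi_{n+1}}$, choose an index $i_X$ with
$|i_X|<T_n/2$ at which $W_{n,i_X}$ equals $\id$,
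$\widehat{\mathsf H}_n$, $\widehat{\mathsf V}_n$, respectively. For
$j\in\mathcal J_{n+1}$ and $z\in Q(\rho_{n+1})$,
Lemma~\ref{lem:returns}(ii) gives
\[
 \iota_{n+1,j+i_X}(z)=\iota_{n,i_X}\bigl((c_j,0)+r_nz\bigr),
 \qquad (c_j,0)+r_nz\in U_j .
\]
By \eqref{eq:M} and Lemmas~\ref{lem:realize} and~\ref{lem:reproduce},
$M_n\,\iota_{n+1,j+i_X}=AX$ on $Q(\rho_{n+1})$. Here $A$ is affine, with
linear part $\delta_{n+1}L_{\mu_n}$ for the third type and
$\delta_{n+1}L_1$ for the other two.

By Lemma~\ref{lem:returns}(i), we can assign strictly increasing elements
of $\mathcal J_{n+1}$ to the list of stage $n+1$, negative for the first
block and positive for the others. If a letter of type $X$ is assigned $j$,
place it at $j+i_X$. The elements of $\mathcal J_{n+1}$, among which is
$0$, are at least $T_n$ apart. These shifts therefore preserve both order
and sign. Finally, $|j+i_X|\le T_{n+1}/4+T_n/2<T_{n+1}/3$.
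\end{proof}

With these placements, define
\begin{equation}\label{eq:GF}
 G_0=\id,\qquad G_{n+1}=G_nM_n,\qquad F_n=G_nRG_n^{-1}.
\end{equation}
Then
\begin{equation}\label{eq:P}
 F_{n+1}=F_nP_n,\qquad\text{where }P_n:=G_n\Delta_nG_n^{-1}.
\end{equation}

\section{The derivative estimates}\label{sec:estimates}

Differences of annulus maps are taken in the lifts that agree near
$\partial\A$. For an area-preserving diffeomorphism $G$ of $\A$ or $\R^2$
and $k\ge1$, put
\[
 |G|_k=\max_{1\le i\le k}
 \max\bigl\{\|D^iG\|_\infty,\|D^i(G^{-1})\|_\infty\bigr\}^{1/i}\ge1 .
\]
Fa\`a di Bruno's formula gives
\begin{equation}\label{eq:product}
 |GG'|_k\le C_k|G|_k|G'|_k .
\end{equation}
If $P=\id+f$ and $\|f\|_{C^k}\le C_k$, then
\begin{equation}\label{eq:conjugation}
 \|GP-G\|_{C^k}+\|GPG^{-1}-\id\|_{C^k}
 \le C_k\,|G|_{k+1}^{2k+1}\,\|f\|_{C^k}.
\end{equation}
To see this, differentiate $GP-G=\int_0^1\bigl(DG\circ(\id+tf)\bigr)f\,dt$
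up to order $k$, and then compose with $G^{-1}$.

\subsection{The accumulated conjugacies}

\begin{lemma}\label{lem:G}
For all $n\ge0$ and $k\ge1$ we have $|G_n|_k\le C_kT_{n+1}$.
\end{lemma}

\begin{proof}
Because the blocks in \eqref{eq:list} cancel, each $W_{n,j}$ is an initial
segment of $\widehat{\mathsf E}_n$, $\widehat{\mathsf H}_n$ or
$\widehat{\mathsf V}_n$. By \eqref{eq:size}, it is a product of at most
$C\log(1/\delta_{n+1})$ maps with $|\cdot|_k\le C_k$. For $n\ge1$ these
maps are the letters, which are bounded by (P1) and \eqref{eq:nudge}. For
$n=0$ we group equal consecutive letters into flow maps of time at most
one.

Conjugation by $\iota_{n,j}$ multiplies $|\cdot|_k$ by at most
$1/\delta_n$. Thus \eqref{eq:product} gives
$\log|M_n|_k\le C_k\log(1/\delta_{n+1})$. The numbers $\log(1/\delta_n)$ at
least double at each step, so $\log|G_n|_k\le C_k\log(1/\delta_n)$. The
first relation in \eqref{eq:scales} completes the proof.
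\end{proof}

\subsection{The stage increment}

Lemma~\ref{lem:G} controls $G_{n-1}$ in terms of $T_n$. The remaining
factor $M_{n-1}$ of $G_n$ is far more distorted, but its distortion cancels
against that of the letters.

\begin{proposition}\label{prop:increment}
For $n\ge1$ and $k\ge1$,
\begin{equation}\label{eq:increment}
 \|F_{n+1}-F_n\|_{C^k}\le C_k\delta_nT_n^{C_k}\le\frac{C_k}{T_n}.
\end{equation}
For $0<\beta<1$,
\begin{equation}\label{eq:first}
 \|F_1-R\|_{C^{1,\beta}}\le CT_0^{(1+\beta)(1+\gamma)-2}.
\end{equation}
\end{proposition}

\begin{proof}
We begin with stage $0$, where $P_0=\Delta_0$ and $F_1-R=\Delta_0-\id$.
Since $\delta_0K_0\le1$, \eqref{eq:defect} and \eqref{eq:first-letters}
give
\[
 \|P_0^{\pm1}-\id\|_{C^1}\le\frac C\nu,\qquad
 \|D^k(P_0^{\pm1})\|_\infty\le\frac{C_k\delta_0^{1-k}}{\nu}\quad(k\ge2).
\]
Interpolation between the first and second derivatives yields
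$\|F_1-R\|_{C^{1,\beta}}\le C\delta_0^{-\beta}/\nu$, which is
\eqref{eq:first}. We also obtain $|P_0|_k\le C_k/\delta_0\le C_kT_0^2$.

Now let $n\ge1$ and put $\widetilde P_n=M_{n-1}\Delta_nM_{n-1}^{-1}$. By
\eqref{eq:defect}, this map is supported in the disjoint images under
$M_{n-1}$ of the levels that carry a letter. Suppose that level $j$ carries
$X^{-1}p_wX$, and write $A=A_{n,j}$. On the image of this level,
\eqref{eq:matched} gives
\[
 \widetilde P_n=(AX)(X^{-1}p_wX)(AX)^{-1}=Ap_wA^{-1}.
\]
The linear parts of $A$ and $A^{-1}$ have norms at most $\delta_nT_n$ and
$T_n/\delta_n$, respectively. Using \eqref{eq:nudge} and
$\delta_n\rho_n=1/(4T_n)$, we obtain, for all $k\ge0$,
\begin{equation}\label{eq:Ptilde}
 \|D^k(\widetilde P_n^{\pm1}-\id)\|_\infty
 \le C_k\,\delta_nT_n\Bigl(\frac{T_n}{\delta_n}\Bigr)^{k}T_n^2\rho_n^{-k}
 \le C_k\delta_nT_n^{2k+3}.
\end{equation}
Note that $\delta_n$ times any fixed power of $T_n$ is bounded. As
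$P_n=G_{n-1}\widetilde P_nG_{n-1}^{-1}$, Lemma~\ref{lem:G} and
\eqref{eq:conjugation} give
\[
 \|P_n^{\pm1}-\id\|_{C^k}\le C_k\delta_nT_n^{C_k},
 \qquad\text{and hence}\qquad |P_n|_k\le C_k .
\]
Since $F_n=RP_0\cdots P_{n-1}$, it follows from \eqref{eq:product} that
$|F_n|_k\le C_k^{\,n}T_0^2$. The lower bound in \eqref{eq:schedule} gives
$n\le\log T_n$, so $|F_n|_k\le T_n^{C_k}$. Applying \eqref{eq:conjugation}
to $F_{n+1}-F_n=F_nP_n-F_n$ proves \eqref{eq:increment}.
\end{proof}

\section{Smooth convergence and completion to the disk}
\label{sec:convergence}

\begin{proposition}\label{prop:convergence}
Every schedule with $T_0$ sufficiently large gives a map $F$ with all the
properties in Theorem~\ref{thm:main}. For $0<\beta<1$ it satisfies
\begin{equation}\label{eq:close}
 \|F-\mathcal R_\alpha\|_{C^{1,\beta}(\D)}
 \le CT_0^{(1+\beta)(1+\gamma)-2}+CT_0^{-1}.
\end{equation}
\end{proposition}

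\begin{proof}
By \eqref{eq:increment}, $F_n$ converges in $C^\infty$ to a smooth map
$F:\A\to\A$ with $\det DF=1$. A $2\times2$ matrix of determinant one has
the same norm as its inverse, so the maps $F_n^{-1}$ are uniformly
Lipschitz. Hence $F$ is bijective, and it is a smooth area-preserving
diffeomorphism.

Put $\A_n=\T\times[-1/T_n,1/T_n]$. For $m\ge n$, the map $M_m$ is supported
in $\A_n$. Thus $G_m=G_n$ on the $R$-invariant set $\A\setminus\A_n$.
Letting $m\to\infty$ in $F_mG_m=G_mR$ gives
\begin{equation}\label{eq:frozen}
 FG_n=G_nR\qquad\text{on }\A\setminus\A_n .
\end{equation}
In particular, $F=R$ outside $\A_0$.

We next exclude periodic points. The map $M_n^{-1}$ preserves each level of
its tower, so it moves points by at most $1/T_n$. Since
$G_{n+1}^{-1}=M_n^{-1}G_n^{-1}$, the maps $G_n^{-1}$ converge uniformly to
a continuous map $h:\A\to\A$. From $G_n^{-1}F_n=RG_n^{-1}$ we get
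\[
 hF=Rh .
\]
As $R$ has no periodic point, neither does $F$.

The closed annuli $G_n(\A_n)$ are nested, because $M_n(\A_n)=\A_n$. Their
areas tend to zero, so their intersection $\Lambda$ is a continuum of zero
area. Outside $G_n(\A_n)$ we have $h=G_n^{-1}$. It follows that
$\Lambda=h^{-1}(\T\times\{0\})$, so $\Lambda$ is invariant. It also follows
that $h$ is a smooth diffeomorphism from $\A\setminus\Lambda$ onto
$\A\setminus(\T\times\{0\})$.

We now prove non-rigidity. Regard $x$ as a real coordinate near $0$, and set
\[
 \Omega_n^\pm=\{(x,y)\in Q(\delta_nK_n):\ \pm x\ge\delta_n\}.
\]
On level $0$ we have $W_{n,0}=\widehat{\mathsf E}_n$, which equals
$E_{1/r_n}$ on $Q(1)$. By (E2) and \eqref{eq:size},
\begin{equation}\label{eq:stretch}
 (x,y)\in Q(\delta_n),\quad \pm x\ge\delta_{n+1}
 \quad\Longrightarrow\quad M_n(x,y)\in\Omega_n^\pm .
\end{equation}
Since $\delta_{n+1}K_{n+1}\le\delta_n$, this implies
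$M_n(\Omega_{n+1}^\pm)\subset\Omega_n^\pm$.

Let $m\ge1$ and $a=\frac12\normT{m\alpha}>0$. If $a>\delta_0$, then $F^m$
moves the points of $\partial\A$ by more than $2\delta_0$. Otherwise choose
$n$ with $\delta_{n+1}\le a\le\delta_n$, and put $z_\pm=(\pm a,\delta_n)$.
By \eqref{eq:stretch} and the inclusions that follow it,
\[
 G_{n+1}(z_\pm)=M_0\cdots M_n(z_\pm)\in\Omega_0^\pm .
\]
The map $R^m$ sends one of the points $z_\pm$ to the other. Both lie
outside $\A_{n+1}$, because $\delta_n>1/T_{n+1}$. By \eqref{eq:frozen},
$F^m$ sends one of the points $G_{n+1}(z_\pm)$ to the other. The distance
between $\Omega_0^+$ and $\Omega_0^-$ is $2\delta_0$. Therefore
\[
 \max_{z\in\A}\operatorname{dist}(F^m(z),z)\ge2\delta_0
 \qquad\text{for every }m\ge1 .
\]

Finally, embed $\A$ in the interior of $\D\setminus\{0\}$ by
\[
 (x,y)\longmapsto\tfrac12\sqrt{2+y}\;e^{2\pi ix}.
\]
This embedding has constant Jacobian and conjugates $R$ to
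$\mathcal R_\alpha$. Extend $F$ by $\mathcal R_\alpha$, and extend $G_n$
and $h$ by the identity. The resulting disk map has all the properties in
Theorem~\ref{thm:main}. The embedding is fixed, so \eqref{eq:close} follows
by adding \eqref{eq:first} and the estimates \eqref{eq:increment} with
$k=2$.
\end{proof}

\section{Rotation-number schedules}\label{sec:schedules}

It remains to choose the tower heights. A height must not be placed just
before a denominator that is followed by a very large gap. We avoid this by
looking one step ahead.

\begin{proposition}\label{prop:schedule}
If $\kappa(\alpha)<\kappa<1$, then there are schedules with arbitrarily
large $T_0$.
\end{proposition}

\begin{proof}
Put $\Psi(q)=q^{\log\log q}$, and let $q^+$ denote the denominator
following a denominator $q$. For all large $q$,
\[
 q^+\le\exp(q^\kappa),\qquad \Psi(\Psi(q))\le\exp(q^\kappa).
\]
Call $q$ \emph{admissible} if the interval $[\Psi(q),\exp(q^\kappa)]$
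contains a denominator.

We claim that for every large denominator $q$ there is an admissible one in
$[q,\Psi(q)]$. If $q$ itself is not admissible, let $\hat q\ge q$ be the
largest denominator smaller than $\Psi(q)$. Then
\[
 \Psi(\hat q)\le\Psi(\Psi(q))\le\exp(q^\kappa)<\hat q^{\,+}
 \le\exp(\hat q^{\,\kappa}),
\]
so $\hat q$ is admissible. This proves the claim.

Let $T_0$ be any large admissible denominator. Given an admissible $T_n$,
choose a denominator $q\in[\Psi(T_n),\exp(T_n^\kappa)]$, and then an
admissible $T_{n+1}\in[q,\Psi(q)]$. We have $T_{n+1}\ge\Psi(T_n)$ and
$\log T_{n+1}\le T_n^\kappa\log(T_n^\kappa)$. This gives
\eqref{eq:schedule}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Choose $\kappa(\alpha)<\kappa<\gamma<1$, and apply
Propositions~\ref{prop:schedule} and~\ref{prop:convergence}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
Choose $\kappa(\alpha)<\kappa<\gamma$ with $(1+\beta)(1+\gamma)<2$. Then
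$\gamma<1$, and the right-hand side of \eqref{eq:close} is smaller than
$\varepsilon$ once $T_0$ is large.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:herman}]
If $\alpha$ is Diophantine, then $\log q_{n+1}=O(\log q_n)$, so
$\kappa(\alpha)=0$. Every topological conjugate of $\mathcal R_\alpha$ is
$C^0$-rigid, and the map $F$ of Theorem~\ref{thm:main} is not. By part~(i)
of that theorem, $F$ nevertheless lies in the $C^\infty$ closure of the
smooth area-preserving conjugacy class.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:growth}]
We use the displacement estimate \cite[Corollary~B]{AFLXZ} in the following
form: if $f$ is a $C^1$ irrational pseudo-rotation with $\rot(f)=\eta+\Z$
and $\eta>0$, then
\[
 \|f-\id\|_{C^0}\le C\bigl(1+\|Df\|_{C^0}\bigr)\sqrt\eta
\]
with an absolute constant $C$.

Define $\alpha$ by taking its $(n+1)$-st partial quotient to be
$\lceil\exp(3q_n^\theta)\rceil$. Then $\alpha$ is Liouville and
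$\kappa(\alpha)=\theta<1$. Let $F$ be given by Theorem~\ref{thm:main}. For
even $n$ we have $0<q_n\alpha-p_n<1/q_{n+1}$, and the estimate applies to
the pseudo-rotation $F^{q_n}$. Its left-hand side is bounded below
independently of $n$. Hence, for some $c>0$,
\[
 1+\|DF^{q_n}\|_{C^0}\ge c\sqrt{q_{n+1}}
 \ge c\exp\bigl(\tfrac32q_n^\theta\bigr).
\]
The conclusion follows with $m=q_n$ for all large even $n$.
\end{proof}

\end{document}
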